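\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\im}{\mathrm i}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fr}{\mathfrak r}
\newcommand{\eps}{\varepsilon}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\jb}[1]{\langle #1\rangle}
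\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Topological mixing for the 2D cubic NLS]{Instability of all nonzero solutions and topological mixing in $L^2$ for the 2D cubic NLS equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the defocusing cubic nonlinear Schr\"odinger equation on the square torus as a dynamical system on the level sets of the mass, and prove that it is topologically mixing in $L^2$. Given $L^2$ neighborhoods of any two states of equal mass, for every sufficiently large time there is a smooth solution which travels from the first neighborhood to the second in that time. No smallness, symmetry or non-resonance condition is imposed. In particular, one solution can visit any finite list of invariant tori of equal mass, almost all the mass of any state can be sent to an arbitrarily high frequency and brought back, and every $L^2$-continuous first integral is a function of the mass. The main step shows that high-frequency waves of small mass can imitate a prescribed weak external force for an arbitrarily long time.
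\end{abstract}

\maketitle

\section{Introduction}

A non-integrable Hamiltonian system with many degrees of freedom is expected to have orbits which wander through all the phase space that its conservation laws allow. Such orbits may linger near one invariant torus after another, but no torus should be able to hold its neighbors forever. For Hamiltonian PDEs, the evidence for this picture comes mostly from constructions near special and very well understood solutions. The aim of this paper is to prove a global statement of this kind, in the $L^2$ topology, for the cubic Schr\"odinger equation on the square torus.

\medskip
\noindent{\bf 1.1. The dynamical system and its invariant objects.}
Let $\T^2=\R^2/(2\pi\Z)^2$, with Lebesgue measure normalized to be a probability. We study
\begin{equation}\label{NLS}\tag{NLS}
\im\partial_tu+\Delta u=|u|^2u,\qquad u:\R\times\T^2\to\C .
\end{equation}
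Smooth data give global smooth solutions, which conserve the momentum, the mass and the energy. The last two are
\[
M(u)=\int_{\T^2}|u|^2,\qquad \cE(u)=\int_{\T^2}|\nabla u|^2+\tfrac12|u|^4 .
\]
The space $L^2(\T^2)$ carries the symplectic form of the equation and is critical for its scaling. We write $S_M=\{u\in L^2: M(u)=M\}$.

These spheres contain many compact invariant sets. Solutions which depend on one variable solve the integrable equation on the circle, and fill invariant tori of finite or infinite dimension \cite{GK14}. The finite dimensional ones are the \emph{finite-gap tori}. For the equation on the circle these tori are stable in $L^2$ for all time, because the Birkhoff actions are first integrals which are continuous on $L^2$. We shall see that nothing of this stability survives on $\T^2$.

\medskip
\noindent{\bf 1.2. Cascades and Lyapunov instability.}
Much of the work on the long-time dynamics of \eqref{NLS} stems from Bourgain's question on the growth of Sobolev norms \cite{B00}. Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} used chains of resonant rectangles to produce arbitrarily large growth near $u=0$, and Guardia and Kaloshin \cite{GK15} estimated the time it takes. Hani \cite{Hani} proved the instability of plane waves in $H^s$, $0<s<1$, and proposed to establish instability near as many solutions as possible. Guardia, Hani, Haus, Maspero and Procesi \cite{GHHMP} carried this out for a Cantor family of small finite-gap tori, using the reducibility theory of \cite{MP}. They obtained instability in $H^s$ for $0<s<1$, and large amplification of the $H^s$ norm, $s>1$, for data which are $L^2$-close to the torus. They also stressed the idea that such tori should act as islands between which orbits travel. Recently Chen \cite{Chen1} answered Bourgain's question by constructing, for each $s>1$, a solution whose $H^s$ norm tends to infinity. Smooth examples with the sharp growth exponent are announced in \cite{Chen2}.

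All these constructions are perturbative around a zero or one-dimensional background. The part of the solution which cascades has small mass, and the background is left essentially where it was. They do not tell whether an orbit can leave one island and reach another, and they say nothing about a general solution, whose dynamics may be chaotic. These are the questions we address.

\medskip
\noindent{\bf 1.3. Statement of results.}
Our main theorem says that any two pieces of orbit with the same mass can be joined.

\begin{theorem}\label{thm:main}
Let $v_-$ and $v_+$ be smooth solutions of \eqref{NLS} with the same mass $M>0$. For every $t_*\ge0$ and $\eps>0$ there is $T_0$ with the following property. For every $T\ge T_0$ there is a smooth solution $u$ of \eqref{NLS}, of mass $M$, such that
\[
\|u(t)-v_-(t)\|_{L^2}<\eps,\qquad \|u(T-t)-v_+(-t)\|_{L^2}<\eps\qquad\text{for }0\le t\le t_* .
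\]
\end{theorem}

\begin{corollary}\label{cor:main}
Let $M>0$, and give $S_M$ the $L^2$ topology.
\begin{enumerate}
\item \emph{(Mixing)} If $\mathcal U,\mathcal V\subset S_M$ are nonempty and open, then for all large $T$ there is a smooth solution with $u(0)\in\mathcal U$ and $u(T)\in\mathcal V$.
\item \emph{(Diffusion)} Given finitely many nonempty open subsets of $S_M$, some smooth solution visits them in the prescribed order.
\item \emph{(First integrals)} A function on $S_M\cap C^\infty$ which is $L^2$-continuous and constant along solutions is constant.
\item \emph{(Dense orbits)} For a dense set of $u_0\in S_M$ there is $u\in C([0,\infty);S_M)$ with $u(0)=u_0$, which is a locally uniform limit of smooth solutions and whose range is dense in $S_M$.
\end{enumerate}
\end{corollary}

\noindent{\bf 1.4. Comments and remarks on Theorem \ref{thm:main}.}
\begin{enumerate}
\item Take for $v_+$ a plane wave of very high frequency. Then all the mass of $v_-$, up to an arbitrarily small error, is moved to that frequency. Hence every compact invariant subset of $S_M$ is Lyapunov unstable in $L^2$, and nearby orbits reach a distance from it as close to $\sqrt{2M}$ as we wish. This applies to every finite-gap or KAM torus, whatever its size and frequencies. It also applies to the constant solutions, which minimize the energy on $S_M$ and are orbitally stable in $H^1$.

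\item \emph{What is not proved.} The energy is conserved, so the theorem is false in the $H^1$ topology. Our initial data are close to $v_-(0)$ in $L^2$, but they are very large in every $H^s$ with $s>0$. In particular we do not prove that unbounded orbits are generic in $H^s$ for $s>1$, which is the remaining part of the program of \cite{Hani,GHHMP}. We give no estimate of $T_0$. Global well-posedness is known in $H^s$ for $s>0$ \cite{HK}, but we do not use any flow on $L^2$ itself. This is the reason for the wording of Corollary \ref{cor:main}(4).

\item Approximate controllability is known when the equation contains an external force or potential, see for instance \cite{Sar,Ner}. In Theorem \ref{thm:main} there is no external agent. The control, and the whole program that it executes, must be stored in an $L^2$-small part of the initial datum.

\item Several ideas come from earlier work. The strategy of following a resonant toy model placed at high frequencies, with errors measured in $\ell^1$, is that of \cite{CKSTT,GHHMP}, and our averaging lemma is in the spirit of \cite{CDS}. The logarithmic divergence of resonant sums on $\Z^2$, and the special role of Gaussians, appear in \cite{Kis,FGH,HK}. Horseshoes were obtained from coupled resonant rectangles by Melnikov's method in \cite{GGMP}. Replacing a force by rapidly oscillating nonlinear interactions is a standard device of geometric control \cite{Sar}, and steering by the choice of a chaotic orbit is in the spirit of \cite{OGY}. The construction announced in \cite{Chen2} also realizes prescribed couplings through auxiliary degrees of freedom, by a different mechanism.
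\end{enumerate}

\medskip
\noindent{\bf 1.5. Scheme of the proof.}
We join $v_-$ to $v_+$ by a solution of a \emph{forced} equation, and then remove the forces.
\begin{enumerate}
\item In Section \ref{sec:limit} we show that a resonant system living at very high frequencies can be attached to any solution along a single Fourier mode.

\item In Section \ref{sec:toy} we introduce a toy model in which one mode of the solution is coupled to a fast system of eight modes. The fast system has a transverse homoclinic orbit. By choosing how long it waits between homoclinic excursions, we make it exert on average any prescribed small force. It is much faster than the solution on which it acts, so we need no information on the stability of the latter.

\item In Section \ref{sec:approx} we realize the toy model inside \eqref{NLS} by Gaussian wave packets. The logarithmic divergence of resonant sums gives arbitrarily high speed at fixed mass. This removes any force which is small and exchanges little mass with the solution (Theorem \ref{thm:remove}).

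\item In Section \ref{sec:slow} we allow slow forces to extract a large mass and to return it later. The key fact is that the only bounded collision invariants on $\Z^2$ are the constants.

\item In Section \ref{sec:proof} we damp $v_-$ to zero, redistribute the extracted mass among the modes, and then run the damping of $v_+$ backwards in time.
\end{enumerate}
Two estimates on lattice sums are proved in Appendix \ref{app}.

\section{Notation and functional setting}\label{sec:notation}

\subsection{Notation}
We identify $\Z^2$ with the Gaussian integers $\Z[\im]$, so that $\alpha\cdot\beta=\Re(\bar\alpha\beta)$. We write $\|\cdot\|_p$ for the $\ell^p$ norm, $h^s$ for $\ell^2(\Z^2)$ with weight $\jb{k}^s$, and $\delta_k$ for the unit sequence at $k$. For a solution of mass $M$ we set
\begin{equation}\label{gauge}
u(t,x)=e^{-2\im Mt}\sum_{k\in\Z^2}U_k(t)\,e^{\im(k\cdot x-|k|^2t)} .
\end{equation}
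Then \eqref{NLS} becomes $\im\dot U=\cN_t(U)$, where
\begin{equation}\label{defN}
\begin{split}
\cN_t(U)_k&=\sum_{\alpha,\beta}e^{2\im(\alpha\cdot\beta)t}\,U_{k+\alpha}\bar U_{k+\alpha+\beta}U_{k+\beta}-2\|U\|_2^2\,U_k\\
&=\sum_{\alpha,\beta\ne0}e^{2\im(\alpha\cdot\beta)t}\,U_{k+\alpha}\bar U_{k+\alpha+\beta}U_{k+\beta}-|U_k|^2U_k .
\end{split}
\end{equation}
This equation is invariant under the transformations
\begin{equation}\label{sym}
U_k(t)\mapsto e^{\im\theta}e^{\im|k|^2T}U_k(t-T),\qquad U_k(t)\mapsto\bar U_k(-t).
\end{equation}
A sequence is \emph{smooth} if it belongs to every $h^s$. Rectangles are always non-degenerate, and their vertices are listed in cyclic order.

\subsection{Forced solutions}
\begin{definition}
A \emph{force} on $[0,T]$ is a pair $(F,k)$, where $F:[0,T]\to\C$ is bounded and measurable and $k\in\Z^2$. A \emph{forced solution} is a solution $U\in\bigcap_sC([0,T];h^s)$ of
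\begin{equation}\label{forced}
\im\dot U=\cN_t(U)+\sum_jF_j(t)\,\delta_{k_j},
\end{equation}
together with the finite list of forces $(F_j,k_j)$. The $k_j$ need not be distinct. The \emph{flux} and the \emph{cost} of the $j$-th force are
\[
m_j(t)=2\Im\int_0^tF_j\,\bar U_{k_j}\,dt',\qquad c_j=\|F_j\|_{L^\infty}^{2/3}+\|m_j\|_{L^\infty}.
\]
\end{definition}

Thus $m_j(t)$ is the mass which the force has injected up to time $t$. We write $U^n\wto U$ if $U^n_k\to U_k$ uniformly on $[0,T]$ for each $k$. Define
\[
\fM(U)=\inf\Big\{\liminf_{n\to\infty}\|U^n(0)\|_2^2\ :\ U^n\text{ smooth solutions without forces},\ U^n\wto U\Big\},
\]
with $\inf\emptyset=\infty$. The convergence $\wto$ is metrizable, so a diagonal argument gives
\begin{equation}\label{lsc}
U^n\wto U\quad\Longrightarrow\quad \fM(U)\le\liminf_{n\to\infty}\fM(U^n).
\end{equation}
Note also that the flux and the cost of a fixed force are continuous under $\wto$. Sections \ref{sec:limit}--\ref{sec:approx} are devoted to the following result. Its constant depends neither on $T$ nor on $U$.

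\begin{theorem}\label{thm:remove}
There is an absolute constant $C_*\ge1$ such that every forced solution satisfies
\[
\fM(U)\le\|U(0)\|_2^2+C_*\sum_jc_j .
\]
\end{theorem}

\subsection{Local theory}
The map $\cN_t$ is Lipschitz on bounded subsets of $\ell^1$, uniformly in $t$, so \eqref{forced} is locally well posed in $\ell^1$. By Bourgain's trilinear estimates \cite{B93} (see also \cite{BGT}) it is locally well posed in $h^s$ for every $s>0$. In both cases smooth data give smooth solutions.

We record what the contraction argument in Bourgain spaces gives for small solutions. Fix $\varsigma=1/12$ and write $F=\sum_j F_j\delta_{k_j}$. If $\|U(t_0)\|_{h^\varsigma}+\sup_t\|F\|_{h^\varsigma}\le\rho$ and $\rho$ is small, then $U$ exists for $|t-t_0|\le1$ and
\begin{equation}\label{small1}
\Big\|\int_{t_0}^t\cN_{t'}(U)\,dt'\Big\|_{h^s}\le C\rho^2\big(\|U(t_0)\|_{h^s}+\sup_t\|F\|_{h^s}\big),\qquad s\in\{\varsigma,1\}.
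\end{equation}
Two such solutions with the same $F$ satisfy
\begin{equation}\label{small2}
\|U(t)-\tilde U(t)\|_{h^\varsigma}\le(1+C\rho^2)\,\|U(t_0)-\tilde U(t_0)\|_{h^\varsigma}.
\end{equation}

\section{Polynomial frequencies and the limit equation}\label{sec:limit}

We encode frequencies which tend to infinity by polynomials. Let $\Gamma=\Z[\im][X]$, where $X$ is a real indeterminate. For $\alpha,\beta\in\Gamma$ the product $\alpha\cdot\beta=\Re(\bar\alpha\beta)$ lies in $\Z[X]$. The \emph{limit equation} is \eqref{forced} with $\Z^2$ replaced by $\Gamma$, and with the sums in \eqref{defN} restricted to the pairs for which $\alpha\cdot\beta$ is a constant polynomial. For $Y\in\ell^1(\Gamma)$ and $n\in\mathbb N$ we define $Y^{[n]}\in\ell^1(\Z^2)$ by $Y^{[n]}_k=\sum_{p(n)=k}Y_p$.

\begin{lemma}\label{lem:average}
Let $Y\in C([0,T];\ell^1(\Gamma))$ solve the limit equation with forces $(F_j,p_j)$. Let $U^n$ solve \eqref{forced} with forces $(F_j,p_j(n))$, and assume $\|U^n(0)-Y^{[n]}(0)\|_1\to0$. Then $U^n$ exists on $[0,T]$ for large $n$. Moreover $U^n_{p(n)}\to Y_p$ uniformly on $[0,T]$ for every $p\in\Gamma$, and $\|U^n(0)\|_2\to\|Y(0)\|_2$.
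\end{lemma}

\begin{proof}
Evaluation at $n$ is injective on a given finite subset of $\Gamma$ when $n$ is large, and $Y([0,T])$ is compact in $\ell^1$. Hence $Y^{[n]}_{p(n)}\to Y_p$ and $\|Y^{[n]}\|_2\to\|Y\|_2$, uniformly in time.

By the first line of \eqref{defN}, $Y^{[n]}$ solves the equation of $U^n$ up to a residual with two parts. One is $2(\|Y^{[n]}\|_2^2-\|Y\|_2^2)Y^{[n]}$, which tends to zero in $\ell^1$. The other consists of the terms with $\alpha\cdot\beta$ non-constant, and the $\ell^1$ norm of its primitive is at most
\[
\sum_{p}\ \sum_{\alpha\cdot\beta\text{ non-constant}}\ \sup_{t\le T}\Big|\int_0^te^{2\im(\alpha\cdot\beta)(n)\,t'}\,Y_{p+\alpha}\bar Y_{p+\alpha+\beta}Y_{p+\beta}\,dt'\Big| .
\]
Each term tends to zero by the Riemann--Lebesgue lemma. The series is dominated by one whose sum is at most $\int_0^T\|Y\|_1^3\,dt$, so it tends to zero too. Gronwall's inequality now gives $\sup_t\|U^n-Y^{[n]}\|_1\to0$.
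\end{proof}

Let $\Gamma_3\subset\Gamma$ consist of the polynomials of degree at most $3$, and let $Z=X^{10}+\im X^{20}$. For $k\in\Z^2$, the sets $\Z^2$ and $k+Z\Gamma_3$ meet only at $k$. We describe a sequence $Y$ supported on their union by its two restrictions
\[
U=Y|_{\Z^2},\qquad W_\xi=Y_{k+Z\xi}\quad(\xi\in\Gamma_3),\qquad\text{so that }W_0=U_k .
\]
Put
\[
\cR(W)_\xi=\sum_{\alpha,\beta\ne0,\ \alpha\cdot\beta=0}W_{\xi+\alpha}\bar W_{\xi+\alpha+\beta}W_{\xi+\beta}.
\]

\begin{lemma}\label{lem:glue}
For sequences and forces supported on $\Z^2\cup(k+Z\Gamma_3)$, the limit equation reads
\begin{equation}\label{glued}
\begin{split}
\im\dot U&=\cN_t(U)+\cR(W)_0\,\delta_k+\text{forces},\\
\im\dot W_\xi&=\cR(W)_\xi-|W_\xi|^2W_\xi+\text{forces}\qquad(\xi\ne0).
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
Let $p_1,p_2,p_3$ belong to the union, with $p_2\ne p_1,p_3$. Write $p_2-p_3=\alpha+Z\alpha'$ and $p_2-p_1=\beta+Z\beta'$, where $\alpha,\beta\in\Z^2$ and $\alpha',\beta'\in\Gamma_3$. The product of these differences is
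\[
|Z|^2\,\alpha'\cdot\beta'+X^{10}\Re\zeta-X^{20}\Im\zeta+\alpha\cdot\beta,\qquad \zeta=\bar\alpha\beta'+\alpha'\bar\beta .
\]
Comparing degrees, it is constant if and only if $\alpha'\cdot\beta'=0$ and $\zeta=0$. Assume this.

If one of $\alpha',\beta'$ vanishes, then $\zeta=0$ forces the other to vanish, and the three points lie in $\Z^2$. If one of $\alpha,\beta$ vanishes, so does the other, and the three points lie in $k+Z\Gamma_3$ and form a right angle. In the remaining case none of the points is $k$, and $p_2$ lies in one of the two sets while $p_1,p_3$ lie in the other. If $p_2\in\Z^2$, then $\alpha=\beta$, and $\zeta=0$ gives $\alpha'=-\beta'$. Otherwise $\alpha'=\beta'$. Both contradict $\alpha'\cdot\beta'=0$.
\end{proof}

\section{Construction of the toy model}\label{sec:toy}

\subsection{The set $\Lambda$ and the fast Hamiltonian}
For $e_1,e_2,e_3\in\Z[\im]$ let $\Lambda=\{\xi_0,\dots,\xi_7\}$ consist of the points
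\[
(1+\im)e_1,\quad e_1,\quad 0,\quad \im e_1,\quad e_2,\quad(1+\im)e_2,\quad \im e_2,\quad e_3,
\]
in this order. Then $(\xi_0,\xi_1,\xi_2,\xi_3)$ and $(\xi_2,\xi_4,\xi_5,\xi_6)$ are squares. The scalar product of two linearly independent complex linear forms in $(e_1,e_2,e_3)$ does not vanish identically. We can therefore fix $e_1,e_2,e_3$ so that the only right angles in $\Lambda$ are the corners of these squares, and so that no two points of $\Lambda$ share a coordinate. These properties also hold modulo any large prime $Q$, and then no difference of two points of $\Lambda$ is orthogonal to itself modulo $Q$.

For $z=(z_0,\dots,z_7)\in\C^8$ define
\begin{equation}\label{defH}
H(z)=\frac{Q-1}2\sum_\iota|z_\iota|^4+\Big(\sum_\iota|z_\iota|^2\Big)^2+4\Re(z_0\bar z_1z_2\bar z_3)+4\Re(z_2\bar z_4z_5\bar z_6),
\end{equation}
and let $\Phi^\tau$ be the flow of $\im\,dz/d\tau=\partial_{\bar z}H$. Let
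\[
v_1=(1,-1,1,-1,0,0,0,0),\qquad v_2=(0,0,1,0,-1,1,-1,0).
\]
We decompose the vector of actions as
\[
(|z_\iota|^2)_\iota=I^\perp+(Q-1)^{-1/2}(P_1v_1+P_2v_2),\qquad I^\perp\perp v_1,v_2,
\]
and put $\theta_1=-\arg(z_0\bar z_1z_2\bar z_3)$ and $\theta_2=-\arg(z_2\bar z_4z_5\bar z_6)$. The vector $\cI=(I^\perp,H)$ is conserved. The components of $I^\perp$ generate a six-dimensional torus of phase rotations, which commutes with the flow. For fixed $I^\perp$, the variables $(\theta_1,\theta_2,P_1,P_2)$ form a Hamiltonian system with two degrees of freedom, which we call the reduced system.

\begin{lemma}\label{lem:homoclinic}
One can choose the prime $Q$ and a value $\cI^0$ of $\cI$ such that the following holds.
\begin{enumerate}
\item On the level $\cI=\cI^0$, the reduced system has a hyperbolic periodic orbit with positive multipliers, and an orbit homoclinic to it which is transverse within the energy level. Along both orbits no $z_\iota$ vanishes and $d\theta_2/d\tau>0$.
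\item Let $r$ be the period, and let $\Theta_0$ be the increment of $\arg z_0$ over one period. Then $\Theta_0/2\pi$ is irrational.
\item The function
\[
g(z)=\frac{(\Phi^rz)_0-e^{\im\Theta_0}z_0}{1-e^{\im\Theta_0}}
\]
vanishes above the periodic orbit, and its integral along a solution lying above the homoclinic orbit is not zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $I^\perp=(1,1,1,1,1,\eta,\eta,\Omega/2)$ with $\eta,\Omega>0$. We rescale time by $\sqrt{Q-1}$ and drop a constant. The reduced Hamiltonian does not depend on $\Omega$, and equals
\[
2P_1^2+P_1P_2+2P_2^2+4\cos\theta_1+4\eta\cos\theta_2+O(Q^{-1/2}).
\]
For fixed $\eta$ the error is small, with its derivatives, on compact sets.

We first omit the error. On a finite cover we use the canonical variables $(\theta_1,P)$ and $(\vartheta,P_2)$, where $P=P_1+P_2/4$ and $\vartheta=\theta_2-\theta_1/4$. The Hamiltonian becomes
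\[
2P^2+4\cos\theta_1+\tfrac{15}8P_2^2+4\eta\cos(\vartheta+\theta_1/4).
\]
For $\eta=0$ this is a pendulum and a rotor of frequency $\omega=15P_2/4$. The pendulum has a separatrix $\theta^0(t)$ which increases from $0$ to $2\pi$, and along which $P$ reaches the value $2$. The Melnikov function is
\[
\vartheta_0\mapsto\Im\Big(e^{\im\vartheta_0}\int_\R\dot\theta^0(t)\,e^{\im\theta^0(t)/4}\,e^{\im\omega t}\,dt\Big).
\]
At $\omega=0$ the integral is $\int_0^{2\pi}e^{\im\theta/4}d\theta\neq0$. We fix $\omega>0$ for which it is still nonzero. The Melnikov function then has simple zeros. By Melnikov's theorem \cite[\S4.5, \S4.8]{GH}, for small $\eta>0$ the invariant manifolds of the periodic orbits near $\theta_1=0$ and $\theta_1=2\pi$ meet transversally in the energy level. These two orbits cover the same orbit of the reduced system. For $\eta=0$ we have $\dot\theta_2=\omega+\dot\theta_1/4\ge\omega$. We fix a small $\eta$. The whole structure persists under the error term when $Q$ is large, which proves (1).

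Above the periodic orbit we have $z_0(\tau+r)=e^{\im\Theta_0}z_0(\tau)$. Hence, along a homoclinic solution, the function $z_0(\tau+r)-e^{\im\Theta_0}z_0(\tau)$ decays exponentially as $\tau\to\pm\infty$. It is not identically zero. Otherwise $|z_0|^2$, and so $P_1$, would be periodic, whereas $P_1$ varies by almost $2$ along the homoclinic orbit and is almost constant along the periodic one.

Increasing $\Omega$ by $\Omega'$ multiplies $z_0(\tau)$ by $e^{-\im\Omega'\tau}$ and changes $\Theta_0$ into $\Theta_0-\Omega'r$. So it multiplies the above function by $e^{-\im\Omega'(\tau+r)}$. The Fourier transform of that function is analytic and not identically zero. Hence (2) and (3) hold for all but countably many $\Omega$.
\end{proof}

From now on $Q$ and $\cI^0$ are fixed, and constants which depend only on them are called absolute. Along every solution of the fast system we have
\begin{equation}\label{cobound}
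z_0=g(z)+\frac d{d\tau}B(z),\qquad B(z):=\frac1{e^{\im\Theta_0}-1}\int_0^r(\Phi^{\tau'}z)_0\,d\tau' .
\end{equation}
Thus the primitive of $z_0$ drifts only during homoclinic excursions.

\subsection{Homoclinic excursions}
We work modulo those phase symmetries which fix $z_0$. Near the two orbits of Lemma \ref{lem:homoclinic}, a point of the section $\{\theta_2=0\}$ is then described by $x=(\theta_1,P_1)$, $\varphi=\arg z_0$ and $\cI$. For $\cI=\cI^0$ the return map has the form
\[
(x,\varphi)\mapsto(\cP(x),\ \varphi+\Theta(x)).
\]
A smooth planar diffeomorphism is $C^1$-linearizable at a saddle \cite{Har}. So there are $C^1$ coordinates $x=(p,q)$ in which $\cP(p,q)=(\lambda p,q/\lambda)$, with $\lambda>1$, on the box $\{|p|,|q|\le2\}$. By rescaling $p$ and $q$, we can make the box as small as we wish, and arrange that $(1,0)$ lies on the homoclinic orbit and that $\cP^\ell(1,0)=(0,1)$ for some $\ell$. Let $\cJ\ne0$ be the integral of $g$ along the homoclinic solution which has $\varphi=0$ at $x=(1,0)$.

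Given $\rho,A>0$, an \emph{admissible curve} is a map $p\mapsto(p,q(p),\varphi(p))$, defined on $[1-\rho,1+\rho]$, such that
\[
|q|\le\rho^2,\qquad|\Delta q|\le\rho|\Delta p|,\qquad|\Delta\varphi|\le A|\Delta p| .
\]
In this section $\Delta$ denotes the difference of the values at two arbitrary points.

\begin{lemma}\label{lem:excursion}
One can choose the box, and absolute constants $A\ge1$, $\rho$, $n_1$, $\Theta_*$ with $A\rho\le10^{-2}$, such that the following holds. For every admissible curve and every $n\ge n_1$, there is a subinterval on which the $(\ell+n)$-th return $(p',q',\varphi')$ satisfies:
\begin{enumerate}
\item $p'$ maps the subinterval onto $[\frac12,\frac32]$, and $|\Delta p'|\ge20|\Delta p|$;
\item $|q'|\le\frac12\rho^2$, $\ |\Delta q'|\le\frac12\rho|\Delta p'|$ and $|\Delta\varphi'|\le\frac12A|\Delta p'|$;
\item $|\varphi'-\varphi-\Theta_*-n\Theta_0|\le10^{-2}$;
\item the integral of $g$ over these $\ell+n$ returns is within $10^{-2}|\cJ|$ of $e^{\im\varphi}\cJ$.
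\end{enumerate}
\end{lemma}

\begin{proof}
Along any orbit segment contained in the box, the sum of the distances to the saddle is bounded by a constant times the diameter of the box, both measured before rescaling. Choose the box so small that, along any such segment, $\sum|\Theta-\Theta_0|\le10^{-3}$ and $\int|g|\le10^{-3}|\cJ|$. Let $\Theta_*=\sum_{j<\ell}\Theta(\cP^j(1,0))$. By continuity of the first $\ell$ returns, (3) and (4) hold for small $\rho$ whenever the last $n$ returns take place in the box.

Write $\cP^\ell(p,q)=(\tilde p,\tilde q)$. Transversality means that $\partial_p\tilde p(1,0)\ne0$. So, for small $\rho$, along an admissible curve we have $|\Delta\tilde p|\ge c|\Delta p|$ and $|\Delta\tilde q|\le C|\Delta p|$, and the range of $\tilde p$ contains $[-c\rho,c\rho]$. Here $c$ and $C$ do not depend on $\rho$. Since $(p',q')=(\lambda^n\tilde p,\lambda^{-n}\tilde q)$, for large $n$ we obtain (1) and the first two bounds in (2), and the last $n$ returns do take place in the box. Summing two geometric series gives
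\[
|\Delta\varphi'|\le(A+C')|\Delta p|+C'|\Delta p'|,
\]
with $C'\ge1$ independent of $\rho$ and $n$. We take $A=4C'$, then $\rho$ small, and then $n_1$ large.
\end{proof}

Since $\Theta_0/2\pi$ is irrational, we can fix $n_2$ such that the angles $n\Theta_0$, $n_1\le n\le n_2$, come within $\frac1{10}$ of every point of the circle.

\subsection{The toy model}
Let $U$ be a forced solution on $[0,T]$. Denote its first force by $(F,k)$, with flux $m$ and cost $c_1$. The toy model has unknowns $V\in\ell^1(\Z^2)$, $b\in\C$ and $z\in\C^8$, and a large parameter $K$. With $a:=V_k$, it reads
\begin{equation}\label{toy}
\begin{split}
\im\dot V&=\cN_t(V)+2b^2\bar z_0\,\delta_k+\sum_{j\ge2}F_j\,\delta_{k_j},\\
\im\dot b&=2a\bar bz_0+2|z_0|^2b,\\
\im\dot z_\iota&=K\,\partial_{\bar z_\iota}H(z)+2|z_\iota|^2z_\iota+\mathbf 1_{\iota=0}\,\big(2\bar ab^2+4|b|^2z_0\big).
\end{split}
\end{equation}
The force $F$ does not appear in \eqref{toy}. We shall encode it in $z(0)$.

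\begin{proposition}\label{prop:track}
There are absolute constants $\delta_*,C_0>0$ such that the following holds. Let $\mu>0$ satisfy $c_1\le\delta_*\mu$. Then, for all large $K$, system \eqref{toy} has a solution on $[0,T]$ with
\[
V(0)=U(0),\qquad2|b(0)|^2+|z(0)|^2\le C_0\mu,\qquad\sup_{[0,T]}\|V-U\|_1=O(1/K).
\]
\end{proposition}

\begin{proof}
Extend $U$ to $[0,T+1]$ with zero forces. Put $z=\sqrt\mu\,\zeta$, $\kappa=1/(K\mu)$ and $\tau=t/\kappa$. Constants not declared absolute may depend on $U$, $T$ and $\mu$, but not on $K$. We work in the region
\[
\cO:\qquad|\cI(\zeta)-\cI^0|\le\delta',\qquad\mu/2\le|b|^2\le2\mu,\qquad\|V-U(t)\|_1\le1,
\]
where $\delta'$ is a small absolute constant. In $\cO$, and in the time $\tau$, the vector $\zeta$ solves the fast system up to $\kappa$ times a polynomial in $\zeta,a,b$ and their conjugates. This perturbation respects the phase symmetries which fix $\zeta_0$. The variable $y=(t,\cI(\zeta),b,V)$ moves with speed $O(\kappa)$.

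\smallskip
\noindent{\bf Step 1: Persistence of the excursions.}
Let $A_1\ge1$ be at least twice a bound for $\|\dot V\|_1$ in $\cO$, and set
\[
|\Delta y|=A_1|\Delta t|+|\Delta\cI|+|\Delta b|+\|\Delta V\|_1 .
\]
Compare two solutions which start on the section, after the same bounded lapse of $\tau$. Only the equation for $V$ depends explicitly on $t$. In its integral form, the two intervals of integration differ by a set of length at most $2|\Delta t|$, so this dependence contributes at most $(A_1+O(\kappa))|\Delta t|$.

Gronwall's inequality and the transversality of the section now give the following, for each of the finitely many $n\in[n_1,n_2]$. The components $(x',\varphi')$ of the $(\ell+n)$-th return differ from those of the fast system on the level $\cI$ by $\kappa$ times a bounded Lipschitz function of $(x,\varphi,y)$. Moreover
\begin{equation}\label{slowlip}
|\Delta y'|\le3|\Delta y|+C_1\kappa\,(|\Delta x|+|\Delta\varphi|).
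\end{equation}

Call a curve $p\mapsto(p,q,\varphi,y)$ \emph{good} if $(p,q,\varphi)$ is admissible and
\[
|\Delta y|\le C_1(2+A)\,\kappa\,|\Delta p| .
\]
Along a good curve, $(p',q',\varphi')$ differs from the function in Lemma \ref{lem:excursion} by a function of $p$ whose supremum and Lipschitz constant are as small as we wish. For this it suffices to take $\delta'$ small, in an absolute way, and then $\kappa$ small. Hence $p'$ maps some subinterval onto $[1-\rho,1+\rho]$, with $|\Delta p'|\ge10|\Delta p|$. By Lemma \ref{lem:excursion}(2) and \eqref{slowlip}, the image is again a good curve. Items (3) and (4) of that lemma hold with $2\cdot10^{-2}$ in place of $10^{-2}$. All this is valid as long as the solutions stay in $\cO$.

\smallskip
\noindent{\bf Step 2: Choice of the waiting times.}
We start from the good curve $\cC_0$ on which $q=0$, $\varphi=0$ and $y=(0,\cI^0,\sqrt\mu,U(0))$. Given $\cC_j$, we choose $n\in[n_1,n_2]$ and let $\cC_{j+1}$ be the image given by Step 1. Each point of $\cC_j$ is the endpoint of a solution issued from $\cC_0$. Along such a solution put
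\[
f=\frac{\bar F}{2\sqrt\mu\,\bar b^2},\qquad D(\tau)=\int_0^\tau(\zeta_0-f)\,d\tau'-B(\zeta(\tau)).
\]
In $\cO$ we have $|f|\le\delta_*^{3/2}$, and the $\tau$-length of a step is bounded by an absolute constant. So, by \eqref{cobound}, if $\delta_*$ and $\kappa$ are small, the increment of $D$ over a step which starts with phase $\varphi$ is within $|\cJ|/10$ of $e^{\im\varphi}\cJ$.

The oscillation of $D$ on $\cC_j$ is bounded independently of $j$ and $K$. Indeed, the increment of $D$ over a step is a Lipschitz function of the initial value of $p$, uniformly in $K$. For the term $\int f\,d\tau=\kappa^{-1}\int f\,dt$ this uses $|\Delta t|=O(\kappa)|\Delta p|$. In addition, two points of $\cC_j$ come from points of $\cC_{j-i}$ with $|\Delta p|\le10^{-i}$.

Let $\varphi_j$ and $D_j$ be the values at the point $p=1$ of $\cC_j$. We choose $n$ so that $e^{\im(\varphi_j+\Theta_*+n\Theta_0)}\cJ$ makes an angle at most $\frac1{10}$ with $-D_j$. If $D_j=0$, any $n$ will do. At every point of $\cC_{j+1}$, the phase is within $\frac1{10}$ of $\varphi_j+\Theta_*+n\Theta_0$, and $D-D_j=O(1)$. If $|D|$ exceeds a large constant at such a point, the next increment of $D$ therefore makes an angle at most $\pi/4$ with $-D$, whatever the next choice of $n$. That increment is bounded, so $|D|$ decreases. We conclude that $D=O(1)$ along all the solutions constructed.

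\smallskip
\noindent{\bf Step 3: Closing the argument.}
In $\cO$, the functions $a$ and $b$ are Lipschitz in $t$, uniformly in $K$. The bound $D=O(1)$ and an integration by parts give
\begin{equation}\label{primitive}
\int_0^t(2b^2\bar z_0-F)\,dt'=O(\kappa).
\end{equation}
By Gronwall's inequality, $\|V-U\|_1=O(\kappa)$. A second integration by parts gives
\[
\tilde m(t):=2\Im\int_0^t2b^2\bar z_0\,\bar a\,dt'=m(t)+O(\kappa).
\]
By \eqref{toy}, we have $|b|^2=\mu-\tilde m$, and $I^\perp(\zeta)$ has changed by at most $|\tilde m|/\mu\le\delta_*+O(\kappa)$. Finally, the equation for $z$ has the Hamiltonian
\[
KH(z)+\sum_\iota|z_\iota|^4+4\Re(\bar ab^2\bar z_0)+4|b|^2|z_0|^2 .
\]
Its time derivative comes only from $\dot a$ and $\dot b$, and is $O(1)$. Hence $H(\zeta)$ has changed by $O(\kappa)$.

If $\delta_*\le\min(\delta',1)/4$, the inequalities which define $\cO$ thus hold on $\cC_j$ with a margin independent of $K$ and $j$. One more step changes $y$ by $O(\kappa)$, so it takes place in $\cO$, and the induction continues. After finitely many steps we have $t\ge T$ on $\cC_j$. Any point of that curve gives the required solution.
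\end{proof}

\section{The approximation argument}\label{sec:approx}

We now show that, for fixed $K$, the toy model is a limit of \eqref{glued}. Split $\cR=\cR^{\rm ax}+\cR^{\rm ob}$, where $\cR^{\rm ax}$ contains the rectangles whose sides are parallel to the axes, and $\cR^{\rm ob}$ contains the oblique ones. For $N\ge2$ and $j=(j_1,j_2)\in\Z^2$ let
\[
w(j)=N^{-1}\jb{j/N}^{-3},\qquad\psi(j_1)=\Big(\frac2{\pi N^2}\Big)^{1/4}e^{-j_1^2/N^2},\qquad\Psi(j)=\psi(j_1)\psi(j_2).
\]
We regard $z\in\C^8$ as the function on $\Z^2$ which equals $z_\iota$ on $\xi_\iota+Q\Z^2$ and vanishes elsewhere. The next lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:sums}
There is $c_Q>0$ such that, pointwise on $\Z^2$ and uniformly in $N$,
\begin{align}
\cR(w)&\le C(\log N)\,w,\label{sum1}\\
\cR^{\rm ob}(Qz\Psi)&=c_Q(\log N)\,Q\,\partial_{\bar z}H(z)\,\Psi+O(|z|^3w).\label{sum2}
\end{align}
\end{lemma}

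\begin{proof}[Proof of Theorem \ref{thm:remove}]
We use induction on the number of forces. If there are none, the claim is trivial. Otherwise take $\mu>c_1/\delta_*$, fix a large $K$, and let $(V,b,z)$ be given by Proposition \ref{prop:track}. Let $N$ be large, and put $L=\lfloor c_QK^{-1}\log N\rfloor$. We shall spread the fast system over $L$ Gaussian packets of width $N$.

\smallskip
\noindent{\bf Step 1: An invariant set of frequencies.}
Let $\Xi\subset\Gamma_3$ be the set of points $x+\im y$ with
\[
x\in\{0\}\cup(X+\Z),\qquad y\in\{0\}\cup\bigcup_{l=1}^L(lX^3+\Z).
\]
It contains the \emph{blocks} $X+\im lX^3+\Z^2$, $1\le l\le L$. Since $\Xi$ is a product, $\cR^{\rm ax}$ preserves the sequences supported in $\Xi$, and
\begin{equation}\label{axis}
\cR^{\rm ax}(W)(x,y)=2\sum_{x'\ne x,\ y'\ne y}W(x',y)\,\bar W(x',y')\,W(x,y').
\end{equation}
Suppose that three points of $\Xi$ form an oblique right angle with sides $\alpha,\beta$. Then $\Re\alpha\,\Re\beta=-\Im\alpha\,\Im\beta\ne0$. The left side has degree at most $2$, and the right side has degree $0$, $3$ or $6$. So $\alpha$ and $\beta$ are constants, and the whole rectangle lies in one block. Thus $\Xi$ is invariant for \eqref{glued}, and $\cR^{\rm ob}$ acts on each block separately.

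\smallskip
\noindent{\bf Step 2: A uniform Lipschitz bound.}
Let $j\in\Z^2$ be the constant term of $x+\im y$, and define
\[
\varpi(x,y)=\varpi_1(x)\,\varpi_2(y)\,\jb{j/N}^{-3}.
\]
Here $\varpi_1(0)=\varpi_2(0)=1$, and otherwise $\varpi_1=N^{-1/2}$ and $\varpi_2=(NL)^{-1/2}$. We have $\jb{j/N}\le\jb{j_1/N}\jb{j_2/N}$ and $\sum_\Xi\varpi_1^2\varpi_2^2\jb{j/N}^{-3}\le C$. Therefore
\[
\sum_{x',y'}\varpi(x',y)\,\varpi(x',y')\,\varpi(x,y')\le C\varpi(x,y).
\]
The terms with $x'=x\neq0$ or $y'=y\ne0$ contribute only $O(\varpi/N)$ to this sum. On a block we have $\varpi=L^{-1/2}w$, so \eqref{sum1} gives $\cR^{\rm ob}(\varpi)\le CK\varpi$. Hence the vector field of \eqref{glued} is Lipschitz on bounded sets for the norm
\[
\|U\|_1+\sup_{\Xi\setminus\{0\}}|W|/\varpi,
\]
uniformly in $N$.

\smallskip
\noindent{\bf Step 3: The approximate solution.}
For $0\le\iota\le7$ set $f_\iota(0)=h_\iota(0)=0$ and
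\[
f_\iota(X+j_1)=\sqrt Q\,\psi(j_1)\mathbf 1_{j_1\equiv\Re\xi_\iota},\qquad
h_\iota(lX^3+j_2)=\sqrt{Q/L}\,\psi(j_2)\mathbf 1_{j_2\equiv\Im\xi_\iota},
\]
where the congruences are modulo $Q$. The $f_\iota$ have disjoint supports and $\ell^2$ norms $1+O(1/N)$. The same is true of the $h_\iota$. Define
\[
W=a\,\delta_0\otimes\delta_0+b\,(f_0\otimes\delta_0+\delta_0\otimes h_0)+\sum_\iota z_\iota\,f_\iota\otimes h_\iota .
\]
Then $W=O(\varpi)$. In \eqref{axis} we may drop the restriction $x'\ne x$ when $x\ne0$, and the restriction $y'\ne y$ when $y\ne0$, at the price of an error $O(\varpi/N)$. This gives
\begin{align*}
\cR^{\rm ax}(W)={}&2b^2\bar z_0\,\delta_0\otimes\delta_0+(2a\bar bz_0+2|z_0|^2b)(f_0\otimes\delta_0+\delta_0\otimes h_0)\\
&+(2\bar ab^2+4|b|^2z_0)\,f_0\otimes h_0+\sum_\iota2|z_\iota|^2z_\iota\,f_\iota\otimes h_\iota+O(\varpi/N).
\end{align*}
On each block $W=L^{-1/2}Qz\Psi$, so \eqref{sum2} gives
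\[
\cR^{\rm ob}(W)=K\sum_\iota\partial_{\bar z_\iota}H(z)\,f_\iota\otimes h_\iota+O(\varpi/L).
\]
Away from the origin, $|W|^2W=O(\varpi/N)$. Comparing with \eqref{toy}, we see that $(V,W)$ solves \eqref{glued}, with the forces $(F_j,k_j)_{j\ge2}$, up to an error $O(1/L)$ in the norm of Step 2. By Gronwall's inequality, the exact solution with the same initial datum exists on $[0,T]$ for large $N$, and stays $O(1/L)$-close to $(V,W)$.

\smallskip
\noindent{\bf Step 4: Conclusion.}
For fixed $N$ the weight $\varpi$ is summable, so Lemma \ref{lem:average} applies to this exact solution. Evaluating its initial datum at $n$ gives a smooth sequence. We let $n\to\infty$, then $N\to\infty$, and then $K\to\infty$. A diagonal argument gives forced solutions $U^n\wto U$, whose only forces are $(F_j,k_j)_{j\ge2}$, and which satisfy
\[
\limsup_n\|U^n(0)\|_2^2\le\|U(0)\|_2^2+C_0\mu .
\]
Their costs converge to the numbers $c_j$, $j\ge2$. We conclude by the induction hypothesis and \eqref{lsc}, letting $\mu\downarrow c_1/\delta_*$, with $C_*=\max(1,C_0/\delta_*)$.
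\end{proof}

\section{Slow forces with large flux}\label{sec:slow}

Theorem \ref{thm:remove} is not enough for our purpose, because a force which changes the solution substantially may have a large flux. We now show that, for slow forces, only the positive part of the flux has to be paid for.

For a rectangle $\fr=(p_1,p_2,p_3,p_4)$ in $\Z^2$ and a finitely supported sequence $W$, put
\[
v_\fr=\delta_{p_1}-\delta_{p_2}+\delta_{p_3}-\delta_{p_4},\qquad J_\fr=4\Im(\bar W_{p_1}W_{p_2}\bar W_{p_3}W_{p_4}).
\]
We call $J_\fr$ the \emph{current} through $\fr$. Counting each rectangle once, we have
\begin{equation}\label{current}
2\Im\big(\bar W\,\cR(W)\big)=\sum_\fr J_\fr\,v_\fr .
\end{equation}
A \emph{pulse} on $\fr$ is the sequence with values $\chi(t)(1,1,1,\pm\im)$ on the vertices, where $\chi\ge0$ is smooth, unimodal and compactly supported. Its current is $\pm4\chi^4$. By making the pulse long, we can give it any prescribed total current while $\|\chi\|_{C^2}$ is as small as we wish.

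\begin{lemma}\label{lem:gear}
Let $\HH=\{(x,y)\in\Z^2:y\ge y_0\}$. The vectors $v_\fr$ with $\fr\subset\HH$ span a dense subspace of $\{v\in\ell^1(\HH;\R):\sum_pv_p=0\}$.
\end{lemma}

\begin{proof}
By the Hahn--Banach theorem, it suffices to show that a bounded function $\phi$ on $\HH$ which annihilates every $v_\fr$ is constant. Rectangles parallel to the axes give $\phi(x,y)=\phi_1(x)+\phi_2(y)$. The squares with vertices $(x\pm1,y)$ and $(x,y\pm1)$ show that the second differences of $\phi_1$ and of $\phi_2$ are equal to one and the same constant. So $\phi_1$ and $\phi_2$ are bounded polynomials.
\end{proof}

\begin{proposition}\label{prop:slow}
For $R\ge1$ and $\eta>0$ there is $\gamma=\gamma(R,\eta)>0$ with the following property. Let $U$ be a forced solution on $[0,T]$, and let $\cS$ be a set of indices such that, for $j\in\cS$,
\[
F_j\in C^1,\qquad|F_j|+|\dot F_j|\le\gamma,\qquad\max_{[0,T]}|U_{k_j}|<R,\qquad\int_0^T|\dot m_j|\,dt<R .
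\]
Then
\[
\fM(U)\le\|U(0)\|_2^2+\sum_{j\in\cS}\Big(\max_{[0,T]}m_j+\eta\Big)+C_*\sum_{j\notin\cS}c_j .
\]
\end{proposition}

\begin{proof}
We use induction on $\#\cS$, starting from Theorem \ref{thm:remove}. Pick a force $(F,k)$ in $\cS$, with flux $m$. We shall prescribe a $C^1$ function $W(t)$, supported in a fixed finite subset of $\Z^2\setminus\{0\}\subset\Gamma_3$, and put $W_0=U_k$. Then $(U,W)$ solves \eqref{glued} if we replace $F$ by the forces
\[
G_0=F-\cR(W)_0,\qquad G_\xi=\im\dot W_\xi+|W_\xi|^2W_\xi-\cR(W)_\xi\quad(\xi\ne0),
\]
which act at the points $k+Z\xi$. By \eqref{current}, the vector of their fluxes is
\begin{equation}\label{fluxvector}
\mathbf m(t)=m(t)\,\delta_0+\sum_{\xi\ne0}\big(|W_\xi(t)|^2-|W_\xi(0)|^2\big)\delta_\xi-\sum_\fr\Big(\int_0^tJ_\fr\,dt'\Big)v_\fr .
\end{equation}
It suffices to arrange that
\begin{equation}\label{goal}
\sum_{\xi\ne0}|W_\xi(0)|^2\le\max m+\frac\eta2,\qquad\sum_\xi\big(\|G_\xi\|_{L^\infty}^{2/3}+\|\mathbf m_\xi\|_{L^\infty}\big)\le\frac\eta{2C_*}.
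\end{equation}
Indeed, Lemma \ref{lem:average} then gives forced solutions $U^n\wto U$ in which $F$ is replaced by the $G_\xi$, and all fluxes converge. For large $n$ the other forces in $\cS$ still satisfy the hypotheses. The induction hypothesis and \eqref{lsc} then give the claim.

\smallskip
\noindent{\bf Step 1: The rectangles.}
Let $\HH=\{y\ge1\}$. The extracted mass will be stored in the mode $o=-\im$. Consider
\[
\fr_0=(0,\,1+\im,\,2\im,\,-1+\im),\qquad\fr_1=(o,\,2+\im,\,3\im,\,-2+\im).
\]
The vector $\delta_0-v_{\fr_0}-\delta_o+v_{\fr_1}$ is supported in $\HH$ and has sum zero. Put $a_1=-1$. By Lemma \ref{lem:gear} there are rectangles $\fr_2,\dots,\fr_d\subset\HH$ and real numbers $a_2,\dots,a_d$ such that
\[
e:=\delta_0-\delta_o-v_{\fr_0}-\sum_{i=1}^da_iv_{\fr_i}\qquad\text{satisfies}\qquad R\,\|e\|_1\le\frac\eta{4C_*}.
\]
From now on, implicit constants depend only on $R$ and on these choices.

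No rectangle has $0$, $o$ and two points of $\HH$ as its vertices, and three vertices determine a rectangle. Therefore
\begin{equation}\label{only}
\fr_i\text{ is the only rectangle contained in }\fr_i\cup\{0,o\},\qquad0\le i\le d .
\end{equation}

\smallskip
\noindent{\bf Step 2: The motion.}
Let $0<\sigma<h<1$ be small. Put $t_0=0$, and let $t_\nu$ be the first time after $t_{\nu-1}$ at which $h_\nu:=m(t_\nu)-m(t_{\nu-1})$ equals $\pm h$. There are at most $R/h$ such times, and $t_\nu-t_{\nu-1}\ge h/(2R\gamma)$. We set
\[
W_o=\varrho\,e^{\im\vartheta},\qquad\dot\vartheta=\varrho^2,\qquad\varrho(0)^2=\max m+h .
\]

At each time $t_\nu$, $\nu\ge1$, we start a \emph{round}. In a round, for $i=1,\dots,d$ in turn, we send the total current $a_ih_\nu$ through $\fr_i$. For $i\ge2$ we use a pulse with $\|\chi\|_{C^1}\le h$. For $i=1$ we give the three vertices of $\fr_1$ in $\HH$ the values $\chi\,(1,1,\pm\im e^{\im\vartheta})$, again with $\|\chi\|_{C^1}\le h$, and we set $\dot\varrho=\pm2\chi^3$. Then $\frac d{dt}\varrho^2=J_{\fr_1}$. At all other times $\varrho$ is constant. After round $\nu$ we have $\varrho^2=\varrho(0)^2-m(t_\nu)\ge h$, so this prescription is consistent.

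A round can be completed within a time $T_*$ which depends only on $h$ and the $a_i$. We require
\[
\gamma\le\min\big(\sigma^3,\ h/(2RT_*)\big),
\]
so that the rounds do not overlap. The last round may be unfinished at time $T$.

Finally, at all times we add to $W$ the values $(\sigma,\ \bar F/(2\sigma^2),\ \sigma)$ on the three nonzero vertices of $\fr_0$. This addition and its time derivative are $O(\sigma)$.

\smallskip
\noindent{\bf Step 3: The cost.}
Each monomial of $\cR$ involves three distinct modes, and all modes other than $0$ and $o$ are $O(h)$ in $C^1$. Also $\im\dot W_o+|W_o|^2W_o=\im\dot\varrho\,e^{\im\vartheta}$. Hence $G_\xi=O(h)$, and only $O(1)$ of the $G_\xi$ are nonzero.

Between rounds, by \eqref{only}, the only current is $J_{\fr_0}=2\Im(F\bar U_k)=\dot m$. During the rounds, whose total length is at most $T_*R/h$, we have $\dot m=O(\sigma)$, and by \eqref{only} the currents are the prescribed ones up to $O(\sigma)$. So \eqref{fluxvector} gives
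\[
\mathbf m(t)=m(t)\,e+O(h)+O(\sigma T_*/h).
\]
The total cost is thus at most $R\|e\|_1+O(h^{2/3})+O(\sigma T_*/h)$, and the added initial mass is $\max m+O(h)$. We choose $h$, then $\sigma$, and then $\gamma$, depending only on $R$ and $\eta$, so that \eqref{goal} holds.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We need to bring a solution exactly to zero. Damping finitely many modes leaves a remainder which is small in $\ell^2$ but only bounded in $h^1$. The next lemma disposes of it.

\begin{lemma}\label{lem:extinct}
Given $E,\delta>0$, there is $\eps_0>0$ with the following property. Let $r_0$ be smooth, with $\|r_0\|_{h^1}\le E$ and $\|r_0\|_2\le\eps_0$. Then there are forced solutions $U^n$, on intervals $[0,T_n]$, of total cost at most $\delta$, such that $U^n(T_n)=0$ and $U^n(0)\to r_0$ in $h^\varsigma$.
\end{lemma}

\begin{proof}
Put $\rho_0=E^{1/12}\eps_0^{11/12}\ge\|r_0\|_{h^\varsigma}$ and $\rho_{j+1}=\rho_j^{21/20}$. We build a solution $U$ in stages. Stage $j$ starts from a state $r_j$ with $\|r_j\|_{h^\varsigma}\le\rho_j$ and $\|r_j\|_{h^1}\le2E$. It lasts for a time $\tau_j=\lceil\rho_j^{-3/2}\rceil$, and uses the constant force
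\[
F=-\im\,\tau_j^{-1}\,\Pi_jr_j,
\]
where $\Pi_j$ is the projection on $|k|\le\rho_j^{-6/5}$. We count each component of $F$, in each stage, as a separate force.

Without the nonlinearity, the state after time $t$ would be $r_j-(t/\tau_j)\Pi_jr_j$, whose norms do not exceed those of $r_j$. Summing \eqref{small1} over unit intervals shows, by induction on the intervals, that the true state differs from it by at most $C\rho_j^{1/2}\|r_j\|_{h^s}$ in $h^s$, for $s\in\{\varsigma,1\}$. Hence, if $\eps_0$ is small,
\[
\|r_{j+1}\|_{h^\varsigma}\le2E\rho_j^{11/10}+C\rho_j^{3/2}\le\rho_{j+1},\qquad
\|r_{j+1}\|_{h^1}\le E\prod_{i\le j}(1+C\rho_i^{1/2})\le2E,
\]
and the construction continues.

Let $T_n$ be the time at which stage $n$ begins. Let $U^n$ be the solution with the same forces and with $U^n(T_n)=0$. Applying \eqref{small2} backwards in time gives $\|U^n-U\|_{h^\varsigma}\le2\rho_n$ on $[0,T_n]$. In stage $j<n$, H\"older's inequality gives
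\[
\sum_k|F_k|^{2/3}\le C\big(\rho_j^{-12/5}\rho_j/\tau_j\big)^{2/3}\le C\rho_j^{1/15}.
\]
The corresponding fluxes add up to at most $2\int\|F\|_2\|U^n\|_2\,dt\le C\rho_j^2$. The sum of these bounds over $j$ is less than $\delta$ if $\eps_0$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $U^\pm$ correspond to $v_\pm$ through \eqref{gauge}. For small $\kappa>0$, let $\tilde U^\pm$ be the unforced solutions with data $(1-\kappa)U^\pm(0)$. Their mass is $\tilde M=(1-\kappa)^2M$. Fix $\kappa$ so that
\begin{equation}\label{kappa}
M-\tilde M<(\eps/3)^2,\qquad\sup_{|t|\le t_*}\|\tilde U^\pm(t)-U^\pm(t)\|_2<\eps/3 .
\end{equation}
We shall build a forced solution $U$ with $\fM(U)<M$ which joins $\tilde U^-$ to $\tilde U^+$.

\smallskip
\noindent{\bf Step 1: Parameters.}
Choose $\delta>0$ with $(6+2C_*)\delta<M-\tilde M$. Let $\cE_0$ bound the energies of $\tilde U^\pm$, and put $E=(M+\cE_0+1)^{1/2}$. Take $\eps_0$ from Lemma \ref{lem:extinct}, decreased so that $\eps_0^2<\min(\delta,\tilde M)$. Let $\Pi$ be the projection on a set $\mathcal B=\{|k|\le N_0\}$, where $N_0$ is so large that
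\begin{equation}\label{tail}
\|(1-\Pi)f\|_{L^4}\le\eps_0/4\qquad\text{whenever }\|f\|_{H^1}\le E .
\end{equation}

We apply Lemma \ref{lem:gear} to each of the vectors $\delta_k-\delta_0$, $k\in\mathcal B$, with precision $\delta/(2M)$. This gives rectangles $\fr_1,\dots,\fr_d$ and a constant $C_2$ with the following property. If $\varrho^\pm\ge0$ are supported in $\mathcal B$ and $\tilde M-\delta\le\sum_k\varrho_k^\pm\le\tilde M$, then there are real numbers $a_i$ such that
\begin{equation}\label{redistribute}
\sum_i|a_i|\le C_2,\qquad\Big\|\varrho^--\varrho^++\sum_ia_iv_{\fr_i}\Big\|_1\le2\delta .
\end{equation}
Let $\mathcal B'$ be the union of $\mathcal B$ and of the finite sets $\fr_i-\fr_i+\fr_i$. Put
\[
R=2M+C_2+2,\qquad\eta=\delta/\#\mathcal B',\qquad\gamma=\gamma(R,\eta).
\]

\smallskip
\noindent{\bf Step 2: Damping.}
Follow $\tilde U^-$ on $[0,t_*]$. Then apply the forces $F_k=-\im\nu(t)U_k$, $k\in\mathcal B$, where the smooth function $\nu\ge0$ rises from $0$ to a small constant $\nu_0$ in unit time. The function $f=\sum_kU_ke^{\im(k\cdot x-|k|^2t)}$ satisfies
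\[
\frac d{dt}M(f)=-2\nu\|\Pi f\|_{L^2}^2,\qquad
\frac d{dt}\cE(f)=-2\nu\Big(\|\nabla\Pi f\|_{L^2}^2+\Re\int|f|^2f\,\overline{\Pi f}\Big).
\]
The real part in the last formula is at least $\|f\|_{L^4}^3\big(\|f\|_{L^4}-\|(1-\Pi)f\|_{L^4}\big)$. By \eqref{tail} and a continuity argument, as long as $\|f\|_{L^2}\ge\eps_0/2$ the energy does not increase and $\|\Pi f\|_{L^2}^2\ge\frac34\|f\|_{L^2}^2$. So $\|f\|_{L^2}$ reaches $\eps_0$ in finite time. We then lower $\nu$ to zero in unit time, during which $\|f\|_{L^2}$ stays above $\eps_0/2$.

We have $|\dot U_k|\le\|f\|_{L^3}^3+C(M)\le C(E)$. Hence $|F_k|+|\dot F_k|\le\gamma$ if $\nu_0$ is small. The flux of $F_k$ decreases from $0$ to a value $-\varrho_k^-$, and $\tilde M-\delta\le\sum_k\varrho^-_k\le\tilde M$.

From now on we regard the $F_k$ as given functions of time. We apply Lemma \ref{lem:extinct} to the final state, using \eqref{sym} to shift the initial time, and continue the resulting solutions backwards to $t=0$. By continuous dependence in $h^\varsigma$, we obtain a forced solution which ends exactly at zero. Up to the end of the damping, it is as close as we wish to the solution just described, and so are the fluxes of the $F_k$ and their derivatives. We call it the \emph{first half}.

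We repeat this construction for the time reversal of $\tilde U^+$, and reverse time again. This gives the \emph{second half}. It starts at zero, and follows $\tilde U^+$ on $[-t_*,0]$ as closely as we wish. Up to an arbitrarily small error, the fluxes of its slow forces increase from $0$ to numbers $\varrho_k^+\ge0$, with $\tilde M-\delta\le\sum_k\varrho^+_k\le\tilde M$.

\smallskip
\noindent{\bf Step 3: Redistribution.}
Take the numbers $a_i$ from \eqref{redistribute}, and let $e$ be the vector whose norm is estimated there. After the first half we perform $n_*$ rounds. In each round, for $i=1,\dots,d$ in turn, we let $U$ be a pulse on $\fr_i$ with total current $a_i/n_*$. The force needed is $\im\dot U-\cN_t(U)$. It is supported in $\mathcal B'$, and its components satisfy $|F_k|+|\dot F_k|\le\gamma$ if the pulses are small in $C^2$.

Among the pairs of vertices of a rectangle, only the two diagonals have the same midpoint. So $2\Im(\bar U\cN_t(U))=J_{\fr_i}v_{\fr_i}$ during a pulse on $\fr_i$, and the vector of fluxes in this step is
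\[
\big(|U_k(t)|^2\big)_k-\sum_i\Big(\int^tJ_{\fr_i}\,dt'\Big)v_{\fr_i}.
\]
Let $\theta\in[0,1]$ be the fraction of the rounds completed at time $t$. If $n_*$ is large and the pulses are small, the $k$-th component of this vector differs from $\theta(\varrho^-_k-\varrho^+_k)$ by at most $|e_k|+\eta$, and its total variation is at most $C_2+1$.

After the last round we let $U=0$ for as long as necessary. Then we append the second half, transformed by the first symmetry in \eqref{sym} with time shift $T$ and phase $e^{2\im MT}$. This defines a forced solution $U$ on $[0,T]$ for every $T$ larger than some $T_0$.

\smallskip
\noindent{\bf Step 4: Removal of the forces.}
For each $k\in\mathcal B'$ we merge the forces of the two dampings and of Step 3 into a single force. These forces form the set $\cS$, and they satisfy the hypotheses of Proposition \ref{prop:slow}. Up to the errors described above, the flux at $k$ first decreases from $0$ to $-\varrho^-_k$. It then equals $-(1-\theta)\varrho_k^--\theta\varrho_k^+$, and finally increases from $-\varrho_k^+$ to $0$. So it is never positive, apart from those errors, and
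\[
\sum_{k\in\mathcal B'}\max_{[0,T]}m_k\le4\delta .
\]
The remaining forces come from Lemma \ref{lem:extinct}, and have total cost at most $2\delta$. We may assume that $\|U(0)\|_2^2\le\tilde M+\delta$. Proposition \ref{prop:slow} gives
\[
\fM(U)\le\tilde M+(6+2C_*)\delta<M .
\]
So there are smooth unforced solutions $U^n\wto U$ of mass less than $M$.

We can raise their mass to exactly $M$. Indeed, let $U'$ be a smooth unforced solution of mass $M-\beta^2$, with $\beta>0$. Together with the single extra mode $W_1=\beta e^{\im\beta^2t}$, it solves \eqref{glued} with $k=0$. Choose $\beta_l\to\beta$ so that $U'(0)+\beta_l\,\delta_{Z(l)}$ has mass $M$. By Lemma \ref{lem:average}, the solutions with these data converge to $U'$ in the sense of $\wto$.

We may thus assume $\|U^n\|_2^2=M$. Since $U([0,T])$ is compact in $\ell^2$,
\[
\|U^n(t)-U(t)\|_2^2\longrightarrow M-\|U(t)\|_2^2\qquad\text{uniformly on }[0,T].
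\]
On $[0,t_*]$ and on $[T-t_*,T]$, the quantity $\|U(t)\|_2^2$ is as close to $\tilde M$ as we wish. By \eqref{kappa}, for large $n$ and $0\le t\le t_*$, we obtain
\[
\|U^n(t)-U^-(t)\|_2<\eps,\qquad\big\|U^n(T-t)-\big(e^{2\im MT}e^{\im|k|^2T}U_k^+(-t)\big)_k\big\|_2<\eps .
\]
By \eqref{gauge}, these are the two inequalities of the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Smooth functions are dense in $S_M$, so (1) is the case $t_*=0$ of the theorem, and (3) follows from (1). Item (2) follows by induction, taking for $v_-$ the solution already constructed and for $t_*$ the time of its last visit.

For (4), let $u^0$ be any smooth solution of mass $M$, and let $\eps>0$ and $t_0=0$. Let $(\phi_j)_{j\ge1}$ be a dense sequence of smooth elements of $S_M$. Theorem \ref{thm:main} gives, inductively, smooth solutions $u^j$ of mass $M$ and times $t_j\ge t_{j-1}+1$ such that
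\[
\sup_{[0,t_{j-1}]}\|u^j-u^{j-1}\|_{L^2}<2^{-j}\eps,\qquad\|u^j(t_j)-\phi_j\|_{L^2}<2^{-j}\eps .
\]
The $u^j$ converge locally uniformly to some $u$, with $\|u(0)-u^0(0)\|_{L^2}<\eps$ and $\|u(t_j)-\phi_j\|_{L^2}\to0$. Since $S_M$ has no isolated points, the range of $u$ is dense.
\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:sums}}\label{app}

Estimates of this type, without the congruence conditions, are in \cite{FGH,HK}. We use the identity
\begin{equation}\label{pyth}
|j+\alpha|^2+|j+\beta|^2=|j|^2+|j+\alpha+\beta|^2\qquad\text{for }\alpha\cdot\beta=0 .
\end{equation}
We parametrize the orthogonal pairs by $\alpha=se$ and $\beta=t\,\im e$, where $s,t\in\Z\setminus\{0\}$ and $e$ runs over the primitive vectors modulo sign.

\subsection{The upper bound}
By \eqref{pyth}, one of $w(j+\alpha)$ and $w(j+\beta)$ is at most $Cw(j)$. By symmetry we may assume it is the second. Moreover,
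\[
w(j+\alpha)\,w(j+\alpha+\beta)\le Cw(\beta)\big(w(j+\alpha)+w(j+\alpha+\beta)\big).
\]
The sum of $w$ along any arithmetic progression of step $e$ is at most $C(|e|^{-1}+N^{-1})$. Also $\sum_{t\ne0}w(t\,\im e)\le C|e|^{-1}\jb{e/N}^{-2}$. Summing first in $s$ and then in $t$, we get
\[
\cR(w)(j)\le Cw(j)\sum_{e\ne0}\Big(\frac1{|e|^2}+\frac1{N|e|}\Big)\jb{e/N}^{-2}\le C(\log N)\,w(j).
\]
This is \eqref{sum1}.

\subsection{The asymptotic formula}
By homogeneity we may assume $|z|=1$. By \eqref{pyth}, $\Psi(j+\alpha)\Psi(j+\beta)=\Psi(j)\Psi(j+\alpha+\beta)$. Hence
\[
\cR^{\rm ob}(Qz\Psi)(j)=Q^3\,\Psi(j)\sum_e\sum_{s,t\ne0}z(j+\alpha)\,\bar z(j+\alpha+\beta)\,z(j+\beta)\ \Psi^2\big(j+(s+\im t)e\big),
\]
where the two axial directions $e$ are omitted. Since $\Psi^2(j+c)\le CN^2\jb{j/N}^4|c|^{-4}$, the terms with $|e|>N$ contribute $O(\jb{j/N}^4)$ to the sum.

Let $|e|\le N$, and fix $s$ and $t$ modulo $Q$. This fixes the product of the three values of $z$. The points $j+(s+\im t)e$ form a translate of a square lattice of mesh $Q|e|$. In the frame $(e,\im e)$, the function $\Psi^2$ is a product of two Gaussians of integral one. Its sum over these points is therefore $(Q|e|)^{-2}+O((N|e|)^{-1})$. Removing the points with $st=0$ makes an error of the same order. The sum of these errors over $|e|\le N$ is $O(1)$.

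The sum over the residues of $s$ and $t$ depends on $e$ only through the line $\mathfrak l\subset\mathbb F_Q^2$ which it spans. By M\"obius inversion, the number of primitive $e$ with $|e|\le\varrho$ and $e\bmod Q\in\mathfrak l$ is
\[
\sum_{d\le\varrho}\mu(d)\Big(\frac{\pi\varrho^2}{d^2Q_d}+O\Big(\frac\varrho d\Big)\Big)=c_Q\,\varrho^2+O(\varrho\log\varrho)\qquad(\varrho\ge2).
\]
Here $\mu$ is the M\"obius function, $Q_d=1$ if $Q$ divides $d$, and $Q_d=Q$ otherwise. The constant $c_Q$ does not depend on $\mathfrak l$, and it is positive because primitive vectors have positive density. By partial summation, the sum of $|e|^{-2}$ over those $e$ with $|e|\le N$, counted modulo sign, is $c_Q\log N+O(1)$. We obtain
\[
\cR^{\rm ob}(Qz\Psi)(j)=Q\,\Psi(j)\Big(c_Q(\log N)\,\mathcal T(j)+O(\jb{j/N}^4)\Big),
\]
where
\[
\mathcal T(j)=\sum_{\mathfrak l}\ \sum_{\alpha\in\mathfrak l,\ \beta\in\im\mathfrak l}z(j+\alpha)\,\bar z(j+\alpha+\beta)\,z(j+\beta).
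\]

It remains to compute $\mathcal T$. There are $Q+1$ lines, so the terms with $\alpha=\beta=0$ give $(Q+1)|z(j)|^2z(j)$. The terms in which exactly one of $\alpha,\beta$ vanishes give $2(|z|^2-|z(j)|^2)\,z(j)$. The remaining terms run once over the pairs of nonzero orthogonal vectors of $\mathbb F_Q^2$. By the choice of $\Lambda$ and $Q$, only the two squares of $\Lambda$ contribute, and each contributes twice at each of its vertices. Comparing with \eqref{defH}, we find $\mathcal T=\partial_{\bar z}H(z)$. Since $\Psi(j)\jb{j/N}^4\le Cw(j)$, this proves \eqref{sum2}. \qed

\end{document}
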